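\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=27mm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathcal A}
\newcommand{\tM}{\widetilde M}
\newcommand{\tL}{\widetilde\Lambda}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\nul}{\operatorname{null}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\pf}[1]{\medskip\noindent{\bf Proof of #1}\par\nobreak\smallskip}

\title{Hopf rigidity for periodic orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every non-flat Riemannian torus, of any dimension, carries infinitely many closed geodesics with conjugate points. This strengthens the theorem of Hopf and Burago--Ivanov and answers, for geodesic flows, a question of Bialy. No non-degeneracy is assumed. We also show that a closed Riemannian manifold with virtually solvable fundamental group is flat unless one of its closed geodesics has conjugate points. For a non-zero magnetic field on a torus with an arbitrary metric, we find periodic orbits with conjugate points on every energy level above Ma\~n\'e's critical value and on almost every level below it.
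\end{abstract}

\section{Introduction}

A Riemannian torus without conjugate points is flat. This is due to E.~Hopf \cite{H} in dimension two and to Burago and Ivanov \cite{BI} in general. Bialy \cite{Bi} showed that a non-zero magnetic field on a conformally flat torus creates conjugate points, and conjectured the same for all metrics. These theorems are proved by integration over the phase space, and they give no control of the orbit on which the conjugate points occur. It was suggested in \cite{Bi} that such an orbit can always be chosen \emph{periodic}. It was also pointed out there that this is a much harder problem, unsolved even in the absence of a magnetic field.

In this paper we solve this problem for geodesic flows in all dimensions. For magnetic flows we solve it on all supercritical and almost all subcritical energy levels.

When all closed geodesics are non-degenerate, one with conjugate points is provided by the Morse inequalities. But a rigidity theorem cannot be proved by perturbing the metric, so one has to allow degenerate, non-isolated closed geodesics whose lengths accumulate. The closest earlier work is that of Bangert and Klingenberg \cite{BK}. They showed that iteration kills relative homology classes of the loop space, and deduced that an isolated, homologically visible, non-minimal closed geodesic of zero average index forces infinitely many closed geodesics. We keep their strategy, but replace the local analysis of isolated geodesics by Smith theory for the half-turn of loops. Smith inequalities are a familiar tool for iterated Hamiltonian maps \cite{Se,Sh}. What we use here is that a gap in the Morse indices makes the iteration map \emph{injective} in homology.

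On the 2-torus, related characterisations of flatness by closed geodesics were given by Innami \cite{I} and, using an argument of Bangert, by Glasmachers and Knieper \cite{GK}. Periodic magnetic orbits on almost all subcritical levels were found by Contreras \cite{C} and Merry \cite{M}. For conjugate points on non-degenerate magnetic orbits on surfaces see \cite{AMP}.

\section{Main Results}

Manifolds are connected, of dimension $n\ge2$, and all data are $C^\infty$. A closed geodesic is said to have conjugate points if its extension to $\R$ does.

\begin{theorem}\label{T1}
Every non-flat Riemannian metric on $\T^n$ has infinitely many geometrically distinct closed geodesics with conjugate points.
\end{theorem}

\begin{theorem}\label{T2}
A closed Riemannian manifold with virtually solvable fundamental group is flat if and only if none of its closed geodesics has conjugate points.
\end{theorem}

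\begin{remark}
By Bott's iteration formula \cite{Bo}, a closed geodesic has no conjugate points exactly when all its iterates have Morse index zero. So the manifolds of Theorem \ref{T2} are flat as soon as all closed geodesics, iterated ones included, are stable.
\end{remark}

Now let $g$ be a Riemannian metric and $\beta$ a closed 2-form on $\T^n$. The magnetic flow is the Hamiltonian flow of $H=\frac12|p|_g^2$ for the twisted symplectic form $\omega_0+\pi^*\beta$. As in \cite{Bi}, an orbit has conjugate points if the linearised flow carries the vertical subspace at some time to a subspace which is not transversal to the vertical at a later time. Put
$$
s_0=\inf\{\max|\alpha|_g:\ d\alpha=\beta\}\in[0,\infty],
$$
so that $s_0=\infty$ when $\beta$ is not exact. The number $s_0^2/2$ is Ma\~n\'e's critical value.

\begin{theorem}\label{T3}
Suppose that $\beta\not\equiv0$ or that $g$ is not flat.

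(a) For every $s>s_0$ the level $\{H=s^2/2\}$ contains infinitely many periodic orbits with conjugate points.

(b) For almost every $s\in(0,s_0)$ it contains a contractible periodic orbit with conjugate points.
\end{theorem}

\begin{remark}
Theorem \ref{T3} leaves out a set of levels of measure zero. On those levels we settle neither the periodic problem nor the conjecture of \cite{Bi}.
\end{remark}

Behind Theorem \ref{T1} is a fact which is not specifically Riemannian. Our Finsler metrics are strongly convex and need not be reversible.

\begin{theorem}\label{T4}
If a Finsler metric on $\T^n$ has conjugate points, then it has arbitrarily long closed geodesics which have conjugate points and Morse index at most $n+1$.
\end{theorem}

The main ingredient holds on every closed Finsler manifold $M^n$. Let $\Lambda$ be the space of $H^1$ loops $\R/\Z\to M$, and let $\ell$ be the length. For $h\in\pi_1(M)$ let $\Lambda_h$ be the corresponding component, and put
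$$
\Lambda_h^a=\{\gamma\in\Lambda_h:\ \ell(\gamma)<a\},\qquad m(h)=\min_{\Lambda_h}\ell .
$$
Define $\tL$ and $\tL^a$ in the same way for closed loops in the universal cover $\tM$. Homology is always taken with coefficients in $\Z_2$.

If a closed geodesic $\gamma$ has no conjugate points, the Hessian of the energy is positive definite on the fields vanishing at $t=0$. These form a subspace of codimension $n$, hence
\begin{equation}\label{low}
\ind\gamma+\nul\gamma\le n .
\end{equation}
Here $\nul\gamma$ is the dimension of the whole kernel, which contains $\dot\gamma$. For $L\ge0$ consider the following condition, in which iterated geodesics are included.
\begin{quote}
$(C_L)$\quad Every closed geodesic of length $>L$ either has no conjugate points or has index at least $n+2$.
\end{quote}
If $\gamma$ has conjugate points, then $\ind\gamma^k\to\infty$. So $(C_L)$ holds for some $L$ whenever only finitely many geometrically distinct closed geodesics have conjugate points.

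\begin{theorem}\label{T5}
Let a closed Finsler manifold $M^n$ satisfy $(C_L)$. Then:

(a) $H_j(\Lambda_h,\Lambda_h^a)=0$ for all $j\le n+1$ and $a>\max(L,m(h))$, and $H_j(\tL,\tL^a)=0$ for all $j\le n+1$ and $a>L$;

(b) $m(h^2)=2m(h)$ whenever $m(h)>L$.
\end{theorem}

On a torus, Theorem \ref{T5} says that in all but finitely many homotopy classes the shortest closed geodesics pass through every point. From this we deduce that all geodesics are minimal.

\section{Proofs}

We first prove Theorems \ref{T1}--\ref{T4} assuming Theorem \ref{T5}, and then Theorem \ref{T5} itself. The lemmas are stated where they are needed and proved at the end.

Let $F$ denote the Finsler metric, $F^*$ the dual norm and $d$ the distance on $\tM$. Then $m(h)=\min_xd(x,hx)$. The limit $\tau(h)=\lim d(x,h^kx)/k$ does not depend on $x$, and $k\tau(h)\le m(h^k)\le d(x,h^kx)$. Thus $\tau(h)=\lim m(h^k)/k$. Under $(C_L)$, Theorem \ref{T5}(b) therefore gives
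\begin{equation}\label{tau}
\tau(h)=m(h)\quad\mbox{if } m(h)>L .
\end{equation}

Suppose in addition that $\pi_1(M)=\Z^n$, and that for every $h$ the map $\ev:\Lambda_h\to M$, $\gamma\mapsto\gamma(0)$, is onto in $H_n$. Let $a>m(h)>L$. By Theorem \ref{T5}(a), $H_n(\Lambda_h^a)\to H_n(M)$ is onto as well, so $\ev(\Lambda_h^a)=M$. This means that $d(x,hx)<a$ for all $x$. Letting $a\to m(h)$ we obtain
\begin{equation}\label{const}
d(x,hx)=\tau(h)\quad\mbox{for all $x\in\tM$ and all but finitely many $h\in\Z^n$.}
\end{equation}

When $\pi_1(M)=\Z^n$, the function $\tau$ extends to a possibly non-symmetric norm $\|\cdot\|$ on $\R^n$, the stable norm. Let
$$
B=\{c:\ c\cdot\rho\le\|\rho\|\mbox{ for all }\rho\in\R^n\}
$$
be the dual ball. We say that a function $u$ on $\tM$ \emph{calibrates} an $F$-unit speed geodesic $\gamma:\R\to\tM$ if $u(\gamma(t))-t$ is constant.

\begin{lemma}\label{L1}
Let $(M^n,F)$ be a closed Finsler manifold with $\pi_1(M)=\Z^n$ which satisfies \eqref{const}. Then there are $C^1$ functions $u_c$ on $\tM$, $c\in\partial B$, with
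$$
F^*(du_c)=1,\qquad u_c(hx)=u_c(x)+c\cdot h,
$$
such that every geodesic is calibrated by one of them. In particular all geodesics of $\tM$ are minimal, and there are no conjugate points.
\end{lemma}

\begin{lemma}\label{L2}
If moreover $F(v)=|v|_g+\alpha(v)$, where $g$ is a Riemannian metric and $\alpha$ is a 1-form with $|\alpha|_g<1$, then $g$ is flat and $d\alpha=0$.
\end{lemma}

\pf{Theorems \ref{T4} and \ref{T1}}

If the conclusion of either theorem fails, then $(C_L)$ holds for some $L$. On $\T^n$ the straight loops form a section of $\ev$, so \eqref{const} holds. By Lemma \ref{L1} there are no conjugate points. In the Riemannian case the metric is then flat, by \cite{BI} or by Lemma \ref{L2}. $\Box$

\pf{Theorem \ref{T2}}

Flat manifolds have no conjugate points. Conversely, suppose that no closed geodesic has conjugate points. Then $M$ and its finite covers satisfy $(C_0)$.

We claim that $\tM$ is $\Z_2$-acyclic. For small $a$, the inclusion $\tL^a\to\tL$ is homotopic to a map into the set $\tM$ of constant loops, which is a retract of $\tL$. So Theorem \ref{T5}(a) gives $H_j(\tL,\tM)=0$ for $j\le n+1$. Suppose that $k$ is the first positive degree with $H_k(\tM)\ne0$. Then $2\le k\le n$, and the first non-zero reduced homology group of the based loop space is $H_{k-1}(\Omega\tM)\cong H_k(\tM)$. The Serre spectral sequence of $\ev$ gives $H_{k-1}(\tL,\tM)\cong H_{k-1}(\Omega\tM)\neq0$, a contradiction. Thus $\tM$ is $\Z_2$-acyclic, and hence so is $\Omega\tM$.

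Next we show that $\pi_1(M)$ is virtually abelian, by a translation length argument of the kind used in \cite{CS}. By \eqref{tau} there is $\delta>0$ with $\tau(h)\ge\delta$ for all $h\ne1$. In particular there is no torsion. Let $G$ be a solvable subgroup of finite index, and let $A$ be a maximal normal abelian subgroup of $G$.

The centraliser $C(A)$ of $A$ in $G$ equals $A$. Otherwise the last non-trivial derived subgroup of $C(A)/A$ would give a normal subgroup $A'\supsetneq A$ of $G$ whose commutators are central in $A'$. For $x,y\in A'$ we would have $[x,y]^{k^2}=[x^k,y^k]$, so $\tau([x,y])=0$ and $[x,y]=1$. This contradicts the maximality of $A$.

Since $A$ acts freely and properly on a $\Z_2$-acyclic $n$-manifold, its rank $r$ is at most $n$. The function $\tau(h)+\tau(h^{-1})$ extends to a seminorm on $A\otimes\R=\R^r$, and it is at least $2\delta$ on the non-trivial elements of $A$. By Dirichlet's approximation theorem this seminorm is a norm, and $A$ is a lattice. The group $G/A$ acts faithfully on this lattice and preserves the norm, so it is finite.

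Replace $M$ by the finite cover $\tM/A$. This closed manifold has the $\Z_2$-homology of $\T^r$, so $r=n$. The fibres of $\ev:\Lambda_h\to M$ are homotopy equivalent to $\Omega\tM$, so $\ev$ is a homology isomorphism. Therefore \eqref{const} holds, and the metric is flat by Lemma \ref{L2}. $\Box$

\pf{Theorem \ref{T3}}

Let $\Phi(\gamma)$ be the integral along a curve $\gamma$ in $\R^n$ of a fixed primitive of the lift of $\beta$. The magnetic orbits are the extremals of $\frac12\int|\dot\gamma|^2dt+\Phi$. (The sign convention is immaterial, since changing the sign of $\beta$ reverses the orbits.) In this proof $\ell$ denotes the $g$-length.

Write contractible $H^1$ loops in $\T^n$ as $\gamma=x+\xi$, where $x\in\T^n$ and $\xi:\R/\Z\to\R^n$ satisfies $\xi(0)=0$. On these loops $\Phi$ is well defined. Put
$$
e(\gamma)=\Big(\int_0^1|\dot\gamma|^2dt\Big)^{1/2},\qquad \A_s=s\,e+\Phi .
$$
Filling a loop by a cone gives $|\Phi|\le Ce^2$. On $\{e>0\}$ the functional $\A_s$ is smooth, and its critical points are the contractible periodic orbits of speed $s$, rescaled to period one. It is the free period action functional, minimised over the period. On sets where $e$ is bounded and bounded away from zero, it has bounded gradient and satisfies the Palais--Smale condition \cite{C,M}.

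\begin{lemma}\label{L3}
Suppose that a periodic orbit of speed $s$ has no conjugate points. Then on each finite segment of it, the second variation of $s\ell+\Phi$ is positive on non-zero normal fields vanishing at the ends. If the orbit is contractible, the Hessian of $\A_s$ with respect to $\xi$ is positive definite.
\end{lemma}

\emph{Part (a).} Choose a primitive $\alpha$ of $\beta$ on $\T^n$ with $|\alpha|_g<s$. Up to parametrisation, the orbits of speed $s$ are the geodesics of $F=|\cdot|_g+\alpha/s$. By Lemma \ref{L3}, a periodic orbit without conjugate points is an $F$-geodesic without conjugate points. If (a) fails, then $F$ satisfies $(C_L)$ for some $L$, and hence \eqref{const}. By Lemma \ref{L2}, $g$ is flat and $\beta=0$, contrary to the assumption.

\emph{Part (b).} We use a minimax of dimension $n+1$ together with Struwe's monotonicity argument \cite{St}.

For $s<s_0$ there is a smooth contractible loop $\gamma_0$ with $(s\ell+\Phi)(\gamma_0)<0$. If $\beta$ is not exact, take a large circle in a suitable coordinate plane. If $\beta$ is exact, this is the theorem that $s_0^2/2$ is the critical value of the abelian cover \cite{PP,CIPP}.

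We first construct a section $\zeta$ of $\ev$ on which $\A_s<0$. Choose closed balls $U_1,\dots,U_q\subset\T^n$ and smooth functions $\chi_i:\T^n\to[0,1]$, supported in $U_i$, such that the sets $\{\chi_i=1\}$ cover $\T^n$. For $x\in U_i$ choose a path $p_x$ from $x$ to $\gamma_0(0)$, depending smoothly on $x$. Deform the constant loop at $x$ first to $p_xp_x^{-1}$ and then to $p_x\gamma_0^kp_x^{-1}$, growing the copies of $\gamma_0$ one at a time. Along this deformation $s\ell+\Phi\le C'$, with $C'$ independent of $k$. Let $\zeta_i(x)$ be the loop reached at time $\chi_i(x)$, and the constant loop if $x\notin U_i$. On the concatenation $\zeta(x)=\zeta_1(x)\cdots\zeta_q(x)$ we have
$$
s\ell+\Phi\le qC'+k\,(s\ell+\Phi)(\gamma_0)<0
$$
for large $k$. Reparametrisation with constant speed is continuous in $H^1$ \cite{An} and makes $e=\ell$. This gives the required section.

The section $\zeta$ is homotopic to the section of constant loops. Hence the number
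$$
\kappa(s)=\inf\big\{b>0:\ [\T^n]=0\ \mbox{ in }\ H_n(\{\A_s<b\},\{\A_s<0\})\big\}
$$
is finite, where $[\T^n]$ is the cycle of constant loops. It is also positive. Indeed, $\A_s\ge se/2$ on $\{e\le r\}$ for small $r$. So for $b\le sr/2$, the part of $\{\A_s<b\}$ where $e<r$ is open and closed in $\{\A_s<b\}$, misses $\{\A_s<0\}$, and retracts to $\T^n$. Finally, $\kappa$ is non-decreasing because $\A_s$ is, so it is differentiable at almost every $s\in(0,s_0)$.

Fix such an $s$, and write $\A=\A_s$ and $\kappa=\kappa(s)$. There is $D>0$ with $\kappa(s+\varepsilon)<\kappa+D\varepsilon$ for small $\varepsilon>0$. Thus there is an $(n+1)$-chain $Z$ on which
$$
\A+\varepsilon e<\kappa+D\varepsilon ,
$$
and whose boundary is the sum of $[\T^n]$ and a cycle in $\{\A<0\}$. At the points of $Z$ where $\A\ge\kappa-\varepsilon$ we have $e\le D+1$. Let $K$ be the compact set of critical points with $\A=\kappa$ and $e\le D+1$. Suppose that no orbit in $K$ has conjugate points. (The set $K$ may be empty.)

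Multiply $-\nabla\A$ by a cutoff which equals $1$ on $\{\A\ge\kappa/2,\ e\le D+2\}$ and vanishes outside $\{\A>\kappa/4,\ e<D+3\}$. Let $\varphi$ be the time-one map of this field. It fixes $\partial Z$. If $\gamma\in Z$ and $\A(\varphi\gamma)\ge\kappa-\varepsilon$, then $\A$ drops by at most $(D+1)\varepsilon$ along the trajectory. So the trajectory has length at most $\sqrt{(D+1)\varepsilon}$. For small $\varepsilon$ the cutoff equals $1$ along it, and it contains a point with $|\nabla\A|^2\le(D+1)\varepsilon$. By the Palais--Smale condition, $\varphi(Z)\cap\{\A\ge\kappa-\varepsilon\}$ lies in any prescribed neighbourhood of $K$ once $\varepsilon$ is small.

By Lemma \ref{L3}, $\A$ is uniformly convex in $\xi$ near $K$. By the implicit function theorem, the equation $\partial_\xi\A=0$ defines near $K$ an $n$-dimensional submanifold $\Sigma\supset K$. Every loop $\gamma$ close to $K$ has a unique nearby point $P(\gamma)\in\Sigma$ with the same $x$. The map $P$ is continuous, and $\A$ does not increase along the segment from $\gamma$ to $P(\gamma)$. Move loops along these segments, using a cutoff equal to $1$ near $K$. For small $\varepsilon$ this deforms $\varphi(Z)$, with fixed boundary, into
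$$
Y=\{\A<\kappa-\varepsilon\}\cup\Sigma .
$$
By excision, $H_{n+1}(Y,Y\cap\{\A<\kappa-\varepsilon/2\})$ is the homology of a pair of open subsets of the $n$-manifold $\Sigma$, so it vanishes. Hence $\partial Z$ bounds in $\{\A<\kappa-\varepsilon/2\}$. This contradicts the definition of $\kappa$. $\Box$

\pf{Theorem \ref{T5}}

Let $\psi_k:\Lambda_h\to\Lambda_{h^k}$ be the $k$-fold iteration. Call $a>0$ \emph{regular} if no closed geodesic has length $2^ia$ with $i\ge0$. By Sard's theorem, applied in the polygon spaces recalled below, almost every $a$ is regular. We play the following two lemmas against each other. Both hold also with $\tL$ in place of $\Lambda_h$ and $\Lambda_{h^k}$.

\begin{lemma}\label{L4}
Let $a>m(h)$ and $z\in H_j(\Lambda_h,\Lambda_h^a)$. Then $(\psi_k)_*z=0$ in $H_j(\Lambda_{h^k},\Lambda_{h^k}^{ka})$ for some power $k$ of two.
\end{lemma}

\begin{lemma}\label{L5}
Assume $(C_L)$, and let $a,b$ be regular with $L<a<b$. Then $H_{n+1}(\Lambda_h^b,\Lambda_h^a)=0$. If $0\le j\le n$ and $H_i(\Lambda_{h^2}^{2b},\Lambda_{h^2}^{2a})=0$ for all $j<i\le n$, then the map
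$$
(\psi_2)_*:H_j(\Lambda_h^b,\Lambda_h^a)\longrightarrow H_j(\Lambda_{h^2}^{2b},\Lambda_{h^2}^{2a})
$$
is injective.
\end{lemma}

\begin{remark}
Lemma \ref{L4} is a form of the vanishing theorem of \cite{BK}, which rests on a homotopy of Bangert \cite{Ba}. We include its proof because we need $k$ to be a power of two.
\end{remark}

Call $(h,a,b)$ \emph{admissible} if $a,b$ are regular and $\max(L,m(h))<a<b$. Then $(h^2,2a,2b)$ is admissible too. We show by descending induction on $j\le n+1$ that
\begin{equation}\label{van}
H_j(\Lambda_h^b,\Lambda_h^a)=0\quad\mbox{for all admissible }(h,a,b).
\end{equation}
For $j=n+1$ this is in Lemma \ref{L5}. Suppose it holds in degrees $j+1,\dots,n+1$. For a power $k$ of two consider
$$
H_j(\Lambda_h^b,\Lambda_h^a)\xrightarrow{\ (\psi_k)_*\ }H_j(\Lambda_{h^k}^{kb},\Lambda_{h^k}^{ka})\longrightarrow H_j(\Lambda_{h^k},\Lambda_{h^k}^{ka}).
$$
The first arrow is injective by repeated use of Lemma \ref{L5}. The kernel of the second is the image of $H_{j+1}(\Lambda_{h^k},\Lambda_{h^k}^{kb})$. This group is a direct limit of groups which vanish by the induction hypothesis. So the composition is injective for every such $k$. By Lemma \ref{L4}, each class is sent to zero for some $k$. This proves \eqref{van}.

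Part (a) follows by taking direct limits, as $b\to\infty$ and as regular numbers increase to a given $a$. The argument for $\tL$ is the same.

For (b), note that always $m(h^2)\le2m(h)$. If the inequality is strict and $m(h)>L$, choose regular $a,b$ with
$$
\max\big(L,\tfrac12m(h^2)\big)<a<m(h)<b .
$$
Then $(h^2,2a,2b)$ is admissible, so \eqref{van} and Lemma \ref{L5} give $H_0(\Lambda_h^b,\Lambda_h^a)=0$. This is impossible, since $\Lambda_h^a$ is empty and $\Lambda_h^b$ is not. $\Box$

\pf{Lemma \ref{L1}}

We adapt the construction of invariant graphs in \cite{AABZ}. There the absence of conjugate points is the hypothesis. Here we may use only \eqref{const}.

For $c\in B$ let $S_c$ be the set of functions $u$ on $\tM$ with
$$
u(y)-u(x)\le d(x,y),\qquad u(hx)=u(x)+c\cdot h .
$$
Fix $o\in\tM$. The function $u(x)=\inf_h\big(d(ho,x)+c\cdot h\big)$ is finite, because $d(ho,o)\ge\|-h\|\ge-c\cdot h$, and it belongs to $S_c$.

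If $u\in S_c$ calibrates a geodesic $\gamma$ with $\gamma(0)=x$, then for small $t>0$ and all $y$
$$
u(\gamma(t))-d(y,\gamma(t))\le u(y)\le u(\gamma(-t))+d(\gamma(-t),y).
$$
Both bounds are smooth near $y=x$ and are attained there. Hence $u$ is differentiable at $x$, and $du(x)=\partial_vF(\dot\gamma(0))$.

Let $\rho\in\R^n\setminus\{0\}$ and $x\in\tM$. By Dirichlet's theorem there are $t_i\to\infty$ and $h_i\in\Z^n$ with $h_i-t_i\rho\to0$. By \eqref{const}, for large $i$ a shortest segment from $x$ to $h_ix$ projects to a shortest loop in $\Lambda_{h_i}$. It therefore extends to a unit speed geodesic $\gamma_i$ with $\gamma_i(0)=x$ and $\gamma_i(t+\|h_i\|)=h_i\gamma_i(t)$. Let $\gamma$ be a limit of a subsequence of the $\gamma_i$.

Take any $c\in B$ with $c\cdot\rho=\|\rho\|$, and any $u\in S_c$. The function $t-u(\gamma_i(t))$ is non-decreasing. Over an interval of length $\|h_i\|\to\infty$ it increases by $\|h_i\|-c\cdot h_i\to0$. So $u$ calibrates $\gamma$. Since $\gamma$ does not depend on $c$ or $u$, all these functions $u$ have the same differential at every point $x$. Consequently $\rho$ determines $c$, and $S_c$ contains exactly one function $u_c$ with $u_c(o)=0$. Every $c\in\partial B$ arises from some $\rho$. Thus for each $c\in\partial B$ we have $F^*(du_c)=1$, and $u_c$ calibrates the geodesic with initial covector $du_c(x)$.

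The map $(c,x)\mapsto du_c(x)$ is continuous. Indeed, if $(c_i,x_i)\to(c,x)$, then $u_{c_i}\to u_c$ by the Arzel\`a--Ascoli theorem and uniqueness. Any limit of the geodesics through $x_i$ calibrated by $u_{c_i}$ is then calibrated by $u_c$, so its initial covector is $du_c(x)$.

For fixed $x$ this map is injective in $c$. If $du_c(x)=du_{c'}(x)$, then one geodesic $\gamma$ is calibrated by both functions. Choose $h_i$ with $h_ix$ at bounded distance from $\gamma(i)$. Then
$$
c\cdot h_i=i+O(1),\qquad c'\cdot h_i=i+O(1),\qquad \|h_i\|\le i+O(1).
$$
A limit point $\rho$ of $h_i/i$ satisfies $c\cdot\rho=c'\cdot\rho=\|\rho\|=1$, so $c=c'$.

We have obtained a continuous injection of the $(n-1)$-sphere $\partial B$ into the unit sphere of $T_x^*\tM$. By invariance of domain it is onto. $\Box$

\pf{Lemma \ref{L2}}

This is the ellipsoid argument of \cite{BI}, with the non-symmetric form of John's theorem. Choose the Euclidean structure in which the ellipsoid of least volume containing $B$ is a unit ball, and let $c_0$ be its centre. By John's theorem \cite{J} there are points $c_i=c_0+e_i\in\partial B$ with $|e_i|=1$, and weights $\lambda_i>0$, such that
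$$
\sum\lambda_ie_i=0,\qquad\sum\lambda_i\,e_i\otimes e_i=\mathrm{Id},\qquad\sum\lambda_i=n .
$$

Parametrised by $g$-arclength, the $F$-geodesics form a magnetic flow. It preserves the Liouville probability measure $\mu$ on the unit tangent bundle of $g$. Regard 1-forms as functions on this bundle, and denote Birkhoff averages by a bar. For almost every $v$ there is a rotation vector $R(v)\in\R^n$, for which $\overline{du_c}(v)=c\cdot R(v)$ for all $c\in\partial B$. Put $q=\bar\alpha-c_0\cdot R$. This is the Birkhoff average of a 1-form, so $\int q\,d\mu=0$.

By Lemma \ref{L1}, along the orbit of $v$ we have $du_c=1+\alpha$ for some $c\in\partial B$. Hence
$$
1+q=(c-c_0)\cdot R\le|R| .
$$
The forms $\theta_i=du_{c_i}-\alpha$ have $g$-norm one, so $\int\theta_i^2d\mu=1/n$. Also $\bar\theta_i=e_i\cdot R-q$. Birkhoff averaging is an orthogonal projection in $L^2(\mu)$, and therefore
$$
1\le\Big(\int|R|\,d\mu\Big)^2\le\int\big(|R|^2+nq^2\big)d\mu=\sum\lambda_i\int\bar\theta_i^{\,2}d\mu\le\sum\lambda_i\int\theta_i^2d\mu=1 .
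$$
Thus $q=0$, $|R|=1$ and $\theta_i=e_i\cdot R$ almost everywhere.

The $C^1$ map $\Psi=\sum\lambda_iu_{c_i}e_i:\tM\to\R^n$ then satisfies $d\Psi(v)=R(v)$ almost everywhere. By continuity, $d\Psi(v)$ is a unit vector for every $g$-unit $v$, and it is constant along every orbit. So $\Psi$ is a local isometry of $g$, smooth by the Myers--Steenrod theorem, which takes the orbits to straight lines. Hence $g$ is flat and the Lorentz force vanishes. $\Box$

\pf{Lemma \ref{L3}}

Consider variations $\xi$ with fixed ends of a segment of the orbit, parametrised with speed $s$. Let $Q$ be the second variation of $s\ell+\Phi$. It depends only on the normal part of $\xi$. Let $w_\xi=\langle\nabla_t\xi,\dot\gamma\rangle/s$ be the first variation of the speed. Since
$$
\frac12\int(|\dot\gamma|^2+s^2)dt+\Phi=s\ell+\Phi+\frac12\int(|\dot\gamma|-s)^2dt,
$$
the second variation of the fixed time action is $Q(\xi)+\int w_\xi^2dt$. It is positive definite, because there are no conjugate points.

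If $\eta\neq0$ is normal and $\int w_\eta\,dt=0$, we can add a tangential field vanishing at the ends so as to make $w\equiv0$. Hence $Q(\eta)>0$. Thus, on every segment, $Q$ is positive on a subspace of codimension at most one in the normal fields. Suppose that $Q(\eta)\le0$ for some normal $\eta\ne0$. Then $\eta$ and its translate by a large multiple of the period span, on a longer segment, a plane on which $Q\le0$. This contradiction proves the first assertion.

The second variation of $s(e-\ell)$ is $\int(w_\xi-\bar w_\xi)^2dt$, where $\bar w_\xi$ is the mean value. It is non-negative, and it is positive on non-zero tangential fields vanishing at the ends. So the Hessian of $\A_s$ in $\xi$ is positive on non-zero fields. Being a compact perturbation of a coercive form, it is coercive. $\Box$

\pf{Lemma \ref{L4}}

We drop the subscripts of $\Lambda$. It suffices to prove the following. If $i\ge1$ and $\phi:(D^i,\partial D^i)\to(\Lambda,\Lambda^a)$ is continuous, then for all large $k$ the map $\psi_k\phi$ is homotopic, relative to $\partial D^i$, to a map into $\Lambda^{ka}$. Indeed, $z$ is carried by a map of a finite CW pair. Its vertices can be moved into $\Lambda^a$, because the component is connected and $a>m(h)$. We then treat the other cells one at a time, in order of increasing dimension. At each step we apply a further iteration by a power of two and extend the homotopy.

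By the compression criterion it is enough to deform $\psi_k\phi$ as a map of pairs, and we may assume that $\phi$ is smooth. Write the points of $D^i$ as $(y,t\sqrt{1-|y|^2})$, with $y\in D^{i-1}$ and $|t|\le1$. For fixed $y$ let $\gamma_t$ be the corresponding loop, and let $p[t,t']$ be the arc traced by the base point from $\gamma_t(0)$ to $\gamma_{t'}(0)$. To a point $(t_1,\dots,t_k)\in[-1,1]^k$ assign the loop
$$
\gamma_{t_1}\,p[t_1,t_2]\,\gamma_{t_2}\cdots\gamma_{t_k}\,p[t_k,t_1],
$$
each piece being traversed in time $1/2k$. On the diagonal of the cube this is $\psi_k\gamma_t$ with pauses, which can be inserted by a length preserving homotopy.

Deform the diagonal linearly, with fixed ends, into the path along the edges which raises $t_1,\dots,t_k$ from $-1$ to $1$ one after another. This is continuous in $y$, and for $|y|=1$ the loop does not depend on $t_1,\dots,t_k$. So we obtain a homotopy of maps of $D^i$ which is fixed on the boundary. At its end at most one coordinate differs from $\pm1$, and at most three of the arcs are non-constant. The length is therefore at most $(k-1)\max_{\partial D^i}\ell\circ\phi+C$, with $C$ independent of $k$. This is less than $ka$ for large $k$. $\Box$

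\pf{Lemma \ref{L5}}

We use the standard approximation by broken geodesics (see \cite{R} for Finsler metrics, and \cite{An} for passing between energy and length). Fix $r>0$ smaller than the injectivity radius. Let $P_N$ be the manifold of polygons $(x_i)_{i\in\Z/N}$ in $M$ with $\sum d(x_i,x_{i+1})^2<r^2$, and put
$$
f_N=\Big(N\sum d(x_i,x_{i+1})^2\Big)^{1/2}.
$$
For $0<t<r\sqrt N$ the set $\{f_N\le t\}$ is compact, and the inclusion of $\{f_N<t\}$ into $\{\ell<t\}$ is a homotopy equivalence. On $\{f_N>0\}$ the function $f_N$ is $C^1$, and it is smooth near its critical points. These are the closed geodesics, with their usual index and nullity, and the critical values are their lengths.

Take $N>2b^2/r^2$. Let $Y\subset X$ be the parts of $\{f_{2N}<2a\}\subset\{f_{2N}<2b\}$ which lie in $\Lambda_{h^2}$. The shift of the vertices by $N$ is an involution $\iota$ of $(X,Y)$. Its fixed points are the doubled $N$-gons, on which $f_{2N}=2f_N$. So the polygon model of $(\Lambda_h^b,\Lambda_h^a)$ is an open and closed part of the fixed pair $(X^\iota,Y^\iota)$, and $\psi_2$ corresponds to the inclusion. It is enough to show that $H_j(X^\iota,Y^\iota)\to H_j(X,Y)$ is injective.

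Near $\{2a\le f_{2N}\le2b\}$, approximate $f_{2N}$ by a smooth invariant Morse function $f$, in $C^1$ everywhere and in $C^2$ near the critical set \cite{W}. (After an invariant smoothing, first make the function Morse on the fixed set. Then add, near that set, a small generic multiple of the squared distance to it. Finally perturb on the free part.) Since $2a$ and $2b$ are regular values, this does not change the equivariant homotopy type of $(X,Y)$.

Each critical point of $f$ is close to a closed geodesic $\gamma$ of length $>L$, and its index lies between $\ind\gamma$ and $\ind\gamma+\nul\gamma$. By \eqref{low} and $(C_L)$, this index is not $n+1$. Critical points which are not fixed contribute pairs of cells of that dimension, interchanged by $\iota$.

A fixed critical point contributes the unit disc of its negative space $V=V_+\oplus V_-$, where $\iota=\pm1$ on $V_\pm$. Relative to its boundary, this disc consists of one fixed cell of dimension $\dim V_+$, and of two interchanged cells in each dimension $i$ with $\dim V_+<i\le\dim V$. Such a point is also critical for the restriction of $f$ to the fixed set, with index $\dim V_+$. So it is close to a double $\gamma^2$, where $\gamma$ is a closed geodesic of length $>a>L$, and
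$$
\ind\gamma\le\dim V_+\le\dim V\le\ind\gamma^2+\nul\gamma^2 .
$$
If $\gamma$ has no conjugate points, then neither has $\gamma^2$, and $\dim V\le n$. Otherwise $\dim V_+\ge n+2$ by $(C_L)$.

It follows that $(X,Y)$ is equivariantly homotopy equivalent to a relative $\Z_2$-CW complex \emph{without cells of dimension $n+1$}. The same argument for $f_N$, without the involution, gives $H_{n+1}(\Lambda_h^b,\Lambda_h^a)=0$.

Let $C$ be the relative cellular chain complex over $\Z_2$, let $C^{\rm fix}$ be the subcomplex spanned by the fixed cells, and put $\sigma=1+\iota$. The Smith sequence \cite[Ch.~III]{Br}
$$
0\longrightarrow\sigma C\oplus C^{\rm fix}\longrightarrow C\xrightarrow{\ \sigma\ }\sigma C\longrightarrow0
$$
yields exact sequences
\begin{equation}\label{smith}
H_{i+1}(\sigma C)\longrightarrow H_i(\sigma C)\oplus H_i(X^\iota,Y^\iota)\longrightarrow H_i(X,Y).
\end{equation}
Since $C_{n+1}=0$, we have $H_{n+1}(\sigma C)=0$. By hypothesis $H_i(X,Y)=0$ for $j<i\le n$, so \eqref{smith} gives successively $H_i(\sigma C)=0$ for $i=n,\dots,j+1$. Now \eqref{smith} with $i=j$ gives the required injectivity.

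For $\tL$ use closed polygons in $\tM$. They form a covering of the space of contractible polygons in $M$, and the covering map commutes with $\iota$. Lift $f$ and an invariant gradient flow of $f$. There may now be infinitely many cells, but their dimensions obey the same restrictions, and the fixed points are again the doubled polygons. The rest of the proof is unchanged. $\Box$

\section{Some Open Problems}

The first problem is to remove the exceptional levels in Theorem \ref{T3}. On a given level $s\le s_0$ we have no bound for the lengths of the loops which nearly realise the minimax. A proof on all levels would also establish the conjecture of \cite{Bi} in full.

Theorem \ref{T5} holds on every closed manifold. However, the passage from it to the absence of conjugate points uses the commutativity of the fundamental group. We do not know whether every closed Riemannian manifold with conjugate points has a closed geodesic with conjugate points. Manifolds of dimension at least three which admit a metric of negative curvature are a natural next case.

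Finally, the closed geodesics of Theorem \ref{T1} may need several turns before their conjugate points appear. Does every non-flat torus of dimension $n\ge3$ have a prime closed geodesic of positive Morse index? It would also be interesting to know how fast the number of closed geodesics with conjugate points must grow with the length.

\end{document}
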